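\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oct}{\mathbb{O}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\Jac}{\mathcal{I}}
\newcommand{\bs}{\backslash}
\newcommand{\stint}{\int^{st}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PGSp}{\operatorname{PGSp}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diag}{\operatorname{diag}}

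\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Whittaker--Fourier coefficients on $G_2$]{Whittaker--Fourier coefficients of cusp forms on $G_2$: the formula without temperedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lapid and Mao conjectured a formula which compares the Whittaker--Fourier coefficient of a cusp form with its Petersson norm.
We prove it for the whole generic cuspidal spectrum of $G_2$ over any number field.
It was known before for representations which are tempered at the archimedean places.
The main step is an equality of two vectors in the minimal representation of $E_7$, in which the local components of the cusp form do not appear.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

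Lapid and Mao proposed in \cite{LM1} a formula of Ichino--Ikeda type for Whittaker--Fourier coefficients on any quasi-split group.
For the metaplectic group they reduced it to a local identity \cite{LM2}, which was established at the finite places in \cite{LM3} and for real discrete series in \cite{ILM}.
Recently, Lapid--Mao--Morimoto \cite{LMM} treated the symplectic and even orthogonal groups, and the preprint \cite{W} treated $G_2$.
Both works assume temperedness at all archimedean places.
That this assumption always holds is a case of the Ramanujan--Selberg conjecture.

Here we prove the formula for $G_2$ with no assumption on the local components.

We first recall its shape.
Let $X$ be a split semisimple group over a number field $F$, $N$ a maximal unipotent subgroup and $\psi_N$ a non-degenerate character of $[N]=N(F)\bs N(\A)$.
Using Tamagawa measures, put
\[
\W(\varphi)=\int_{[N]}\varphi(n)\psi_N(n)^{-1}\,dn,\qquad\ip{\varphi}{\varphi'}=\int_{[X]}\varphi\,\overline{\varphi'}.
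\]
The \emph{generic spectrum} is the orthogonal complement, among cusp forms, of those with vanishing Whittaker function. It is multiplicity free.
Let $\pi$ be an irreducible constituent and $S$ a large finite set of places.
By local uniqueness there is a constant $\kappa_\pi$ such that
\begin{equation}\label{eq: kappa}
\W(\varphi)\overline{\W(\varphi')}=\kappa_\pi\stint_{N(F_S)}\ip{\pi(n)\varphi}{\varphi'}\psi_N(n)^{-1}\,dn
\end{equation}
for all $\varphi,\varphi'\in\pi$ which are unramified outside $S$. (For the regularization see \S\ref{sec: stable}.)
Let $\Delta_X^S$ be the inverse of the volume of $\prod_{v\notin S}X(\OO_v)$ and define $c_\pi$ by
\[
\kappa_\pi=\frac{\Delta_X^S}{c_\pi\vol([X])\,L^S(1,\pi,\Ad)}.
\]
The conjecture says that $c_\pi$ is the order of the centralizer, modulo the center, of the parameter of $\pi$.

For $X=G_2$, the representation $\pi$ has a weak transfer $\Pi$ to $\GL_7$ of one of the following types (see \S\ref{sec: minrep}).
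\begin{itemize}
\item[(I)] $\Pi=\tau\boxplus\tau^\vee\boxplus1$, where $\tau$ is cuspidal on $\PGL_3$.
\item[(II)] $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$, where the $\Pi_i$ are distinct, cuspidal and of orthogonal type.
\end{itemize}
We have $L^S(s,\pi,\Ad)=L^S(s,\Pi,\wedge^2)/L^S(s,\Pi)$.

\begin{theorem}\label{thm: main}
Let $\pi$ be any irreducible representation in the generic spectrum of $G_2$ over a number field. Then
\[
c_\pi=\begin{cases}3&\text{in type (I) with }\tau\not\cong\tau^\vee,\\6&\text{in type (I) with }\tau\cong\tau^\vee,\\2^{k-1}/(1+r)&\text{in type (II),}\end{cases}
\]
where $r$ is the number of the $\Pi_i$ which are characters.
\end{theorem}

These are the conjectured values.
An irreducible subgroup of $\SL_3(\C)$ has centralizer $\mathbb Z/3$ in $G_2(\C)$, or $S_3$ in the self-dual case.
In type (II) the centralizer in $\operatorname{SO}_7(\C)$ has order $2^{k-1}$.
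It permutes the $1+r$ stable lines of the spin representation transitively, and the stabilizer is the centralizer in $G_2(\C)$.

The theorem falls short of the general conjecture. It says nothing about the larger exceptional groups, where $L(1,\pi,\Ad)$ is not known to exist.
What it adds to \cite{W} is the removal of the archimedean hypothesis.
The use of the dual pair $G_2\times\PGSp_6$ in $E_7$, of the Shalika period and of the division into two types is common to \cite{W} and this paper, but we use no result of \cite{W}.
The unfoldings in \S\ref{sec: transforms} go back to Ginzburg--Rallis--Soudry \cite{GRS2} and Ginzburg--Jiang \cite{GJ}, and locally to \cite{SW,GS2}.
Comparing Poincar\'e series through a theta kernel is an idea of Mao--Rallis \cite{MR}, and the $L^2$-theory of these models was studied by Gan--Gomez \cite{GG}.

The paper is organized as follows.
In \S\ref{sec: stable} we define the archimedean stable integral for vector valued functions of moderate growth. No decay is required, and this is what makes temperedness unnecessary.
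In \S\ref{sec: transforms} we show that the two Whittaker transforms of the minimal representation are isometries, and in \S\ref{sec: shalika} we relate them to each other.
After a uniqueness statement in \S\ref{sec: technical}, we settle type (I) in \S\ref{sec: reduction} and reduce type (II) to $\PGSp_6$.
In \S\ref{sec: symplectic} we supply the required formula for the symplectic group. Only this last section depends on the preprint \cite{LMM}.

\section{Notation and preliminaries}

\subsection{Conventions}
\begin{itemize}
\item $\psi$ is a non-trivial character of $F\bs\A$. We write $X_v=X(F_v)$ and $X_S=X(F_S)$, and drop the subscript in local arguments.
\item Local measures come from rational gauge forms and the self-dual measure on $F_v$.
On ideles, $d^\times t$ is $dt/|t|$ at $S$ and gives $\OO_v^\times$ volume one outside $S$. Put $\zeta_*^S=\Res_{s=1}\zeta^S(s)$.
\item The sign $\doteq$ means equality up to a factor $|a|_v$ with $a\in F^\times$ independent of $v$.
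We take $S$ so large that these factors cancel over $F_S$ and that all fixed data have good reduction outside $S$. Global vectors are unramified outside $S$.
\item Representations are smooth, and at archimedean places they are Fr\'echet of moderate growth. Functionals are continuous.
For a function $k$ on $X$ we write $k\xi=\int k(x)x\xi\,dx$ and $k^*(x)=\overline{k(x^{-1})}$.
\item $\Sch$ denotes the Schwartz space. For a unimodular subgroup $R\subset X$ with a unitary character $\psi_R$, the space $\Sch(R\bs X,\psi_R)$ consists of the functions
\[
k^\natural(x)=\int_R\overline{k(rx)}\psi_R(r)^{-1}\,dr,\qquad k\in\Sch(X).
\]
Thus $\int_{R\bs X}k^\natural\,\overline\phi=\overline{\int_Xk\phi}$ for any left $(R,\psi_R)$-equivariant $\phi$ of moderate growth.
\end{itemize}

\subsection{Groups}
All groups are split.
\begin{itemize}
\item $\Oct$ is the octonion algebra, $\VV$ is its trace zero part and $G=\operatorname{Aut}\Oct$. The simple roots of $G$ are $\alpha$ (short) and $\beta$ (long).
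\item $H=\PGSp_6$, with symplectic basis $e_i,f_i$ and simple roots $\epsilon_1-\epsilon_2$, $\epsilon_2-\epsilon_3$, $2\epsilon_3$.
Its Siegel parabolic is $P_H=M_HU_H$. We identify $M_H$ with $\GL_3$ so that an element $t$ of the center $T$ acts on $U_H$ by $t$. Then $\delta_{P_H}(t)^{1/2}=|t|^3$.
\item $N_G$ and $N_H=U_H\rtimes N_3$ are the maximal unipotent subgroups. Their non-degenerate characters $\psi_G$, $\psi_H$ are unique up to conjugacy, and we choose them in \S\ref{sec: common}.
We have $\vol([G])=1$ and $\vol([H])=2$.
\item $\JJ$ is the $15$-dimensional cubic Jordan algebra of self-adjoint endomorphisms of the symplectic space, and $\JJ^0$ is its trace zero part.
\item $E\supset G\times H$ is the adjoint group of type $E_7$, with Lie algebra $\mathfrak e=\mathfrak g\oplus\mathfrak h\oplus\VV\otimes\JJ^0$.
We grade $\mathfrak e$, $\VV=\oplus_{|j|\le3}\VV_j$ and $\JJ=\oplus_{|j|\le4}\JJ_j$ so that the simple roots of $G\times H$ have degree one.
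\item $P=MJ$ is the parabolic subgroup of $E$ defined by $T$. The radical $J$ is abelian and $J^*=\operatorname{Herm}_3(\Oct)$. Let $\Omega\subset J^*$ be the set of elements of rank one.
\item $Q=LU$ is the Heisenberg parabolic of $E$ whose radical has as center $Z$ the highest root group of $G$.
We have $(U/Z)^*=F\oplus\JJ\oplus\JJ\oplus F$, the summands being dual to the weights $\beta,\alpha+\beta,2\alpha+\beta,3\alpha+\beta$.
Let $\Omega'$ be the minimal non-zero $L$-orbit. Its points with first coordinate $1$ are $w(X)=(1,X,X^\#,\det X)$, $X\in\JJ$.
\end{itemize}

\subsection{The minimal representation}\label{sec: minrep}
Let $\Theta=\otimes\Theta_v$ be the minimal representation of $E(\A)$ and $\Phi\mapsto\theta_\Phi$ its automorphic realization \cite{GRS1}.
For a rapidly decreasing function $\varphi$ on $[G]$ let $\theta_\Phi(\varphi)=\int_{[G]}\theta_\Phi(x\,\cdot)\overline{\varphi(x)}\,dx$, a function on $[H]$. Define $\theta_\Phi(f)$ similarly for $f$ on $[H]$.
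We use the following known facts.
\begin{itemize}
\item[($\Theta$1)] $\Theta_v$ is unitary and spherical, with parameter $\rho_E-\varpi_4$.
It is the space of smooth vectors in $L^2(\Omega_v)$. Here $J$ acts by multiplication, and $M$ acts geometrically up to a positive character.
It contains $\Sch(\Omega_v)$. Its elements are Schwartz away from $0$, and their derivatives grow at most polynomially at $0$.
For $v\notin S$ the spherical vector is supported on the integral points and equals $1$ on the primitive ones \cite{HKM,KS,GS1}.
\item[($\Theta$2)] $\theta_\Phi(e)=\theta_{\Phi,J}(e)+\sum_{X\in\Omega(F)}\Phi(X)$.
The constant term $\theta_{\Phi,J}$ is the sum of a function which transforms under $T(\A)$ by $|t|^3$ and a function which is invariant under the derived group of $M$ \cite{GRS1,MS,KS}.
\item[($\Theta$3)] The unramified Hecke algebras of $G$ and $H$, and the centers of their enveloping algebras, act compatibly with $G_2(\C)\subset\Spin_7(\C)$ \cite{SWo,HPS}.
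\item[($\Theta$4)] If $\pi$ is generic and cuspidal on $G$, then either it is a weak lift of a cuspidal representation of $\PGL_3$, or its lift $\theta(\pi)$ to $H$ is cuspidal \cite{GRS2}.
\end{itemize}
A generic cuspidal representation of a symplectic or even orthogonal group transfers to an isobaric sum of distinct cuspidal representations of orthogonal type.
The transfer respects archimedean parameters, and all local Langlands exponents are smaller than $\frac12$ in absolute value \cite{CKPS,GRS4}.
Since $\theta(\pi)$ is generic (see \eqref{eq: globA}), the two cases of ($\Theta$4) give the types (I) and (II).

\section{Stable integrals}\label{sec: stable}

In this section $X$ is a split reductive group over $F_v$.
If $v$ is finite and $\phi$ is bi-invariant under an open subgroup, the integral of $\phi\psi_N^{-1}$ over large compact open subgroups of $N$ stabilizes \cite[\S5]{LM2}.

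Let $v$ be archimedean, and let $\|\cdot\|$ be the Hilbert--Schmidt norm in an embedding $X\subset\SL_m$.
A smooth function $\phi$ from $X$ to a Fr\'echet space is called \emph{moderate} if for each continuous seminorm there is an exponent $d$ such that all two-sided derivatives of $\phi$ are $O(\|x\|^d)$.

\begin{lemma}\label{lem: stable}
Let $\phi$ be moderate. Let $\chi_j\in C_c^\infty(X)$ be eventually $1$ on every compact set, with each two-sided derivative bounded uniformly in $j$. Then
\[
\stint_N\phi(n)\psi_N(n)^{-1}\,dn:=\lim_j\int_N\chi_j(n)\phi(n)\psi_N(n)^{-1}\,dn
\]
exists and is independent of the $\chi_j$.
For a given exponent $d$ it is an absolutely convergent integral of a fixed differential operator applied to $\phi$.
\end{lemma}

\begin{proof}
Let $\delta$ be the distribution $\psi_N(n)^{-1}dn$ on $X$ and let $\mathfrak U$ be the complexified enveloping algebra.
Let $\mathcal D$ be the span of the $u*(p\delta)$, where $u\in\mathfrak U$ and $p$ is a polynomial on the real variety $N$.
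Since $n*u=\Ad(n)u*n$, it is a right $\mathfrak U$-module.
It is the tensor product of the enveloping algebra of the opposite Borel subalgebra with the space of the $p\delta$.
Hence the right action of $\operatorname{Lie}N$, shifted by the character, is locally nilpotent, and its eigenvectors lie in $\mathfrak U*\delta$.
By the theorem of Kostant and Skryabin \cite{Ko,Sk}, such a module is generated by its eigenvectors. Thus $\mathcal D=\mathfrak U*\delta*\mathfrak U$.

Taking $p=\|n\|^{2l}$, we obtain a sum $D$ of two-sided derivatives such that
\[
\delta(\phi)=\delta\big(D(\|\cdot\|^{-2l}\phi)\big)
\]
for compactly supported $\phi$. Every derivative of $\|\cdot\|^{-2l}$ is $O(\|\cdot\|^{-2l})$.
Apply this to $\chi_j\phi$, with $l$ large in terms of $d$, and use dominated convergence.
\end{proof}

The stable integral is therefore equivariant under $N$ on both sides. It commutes with continuous linear maps, and it preserves holomorphy in parameters when the bounds are locally uniform.

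For unitary representations we write $\ip{\delta\xi}{\xi'}$ for the stable integral of the matrix coefficient.
For any representation and $g\in\Sch(X)$ the function $x\mapsto gx\xi$ is moderate. We denote its stable integral by $g\delta\xi$; this is a vector in the representation.
The same notation is used at finite places and over $F_S$.

For a parabolically induced representation we have
\begin{equation}\label{eq: jacquet}
\text{the stable integral of a coefficient is the pairing of the two Jacquet integrals.}
\end{equation}
The pairing is the one given by the stable integral on the Levi subgroup.
By transitivity it suffices to treat essentially square-integrable inducing data. At finite places this is in \cite[\S2.3]{LM1}.
At archimedean places both sides are holomorphic in the inducing parameter.
Suppose that the parameter is very positive and that the second vector is compactly supported in the big cell. Then all integrals converge absolutely, and \eqref{eq: jacquet} is Fubini's theorem.
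Uniqueness of Whittaker functionals extends it to all vectors.

In \cite[\S2.5]{LM1} the relation \eqref{eq: jacquet} serves as the archimedean definition, so the two regularizations agree.
In particular, $\ip{\delta\xi}{\xi'}$ is not identically zero on an irreducible generic representation \cite[Remark 5.1]{LM2}.

\section{Explicit Whittaker transforms}\label{sec: transforms}

\subsection{A general computation}\label{sec: general}
The following situation will occur four times. All data are defined over $F$.
Let $X$ be reductive and let $N=D\rtimes N'$ be unipotent, with $D$ a vector group. Let $\psi_N$ be a character of $[N]$.
Let $Y$ be a smooth quasi-affine variety with an action of $X\times N'$ and an invariant gauge form. Let $m:Y\to D^*$ be $X$-invariant and $N'$-equivariant.
Then $X\times N$ acts on functions on $Y$, with $d\in D$ acting by $\psi(\ip{m(\cdot)}{d})$.
Let $Y_\psi$ be the fiber of $m$ over $\psi_N|_D$. We assume that there is an $N'$-stable open set $Y'\subset Y$ with the following properties.
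\begin{itemize}
\item[(Y1)] The map $m$ is submersive on $Y'$, and $N'\times Y'\to Y'\times Y'$ is a closed embedding. The set $Y^\circ=Y'\cap Y_\psi$ is a single $X$-orbit over every field containing $F$.
\item[(Y2)] $\psi_N$ is non-trivial on the stabilizer in $N'$ of each point of $Y_\psi\setminus Y^\circ$.
\end{itemize}
Fix $y_0\in Y^\circ(F)$ and let $R\subset X$ be the stabilizer of $N'y_0$. (It will be unimodular.)
The stabilizer of $y_0$ in $X\times N'$ is the graph of a surjection $\iota:R\to N'$. Put $\psi_R=\psi_N^{-1}\circ\iota$ and
\[
I_\Phi(x)=\int_{N'}\Phi(x^{-1}n^{-1}y_0)\psi_N(n)^{-1}\,dn.
\]

\begin{lemma}\label{lem: general}
At every place the following hold.
\begin{enumerate}
\item $\Sch(Y)$ is spanned by $\Sch(Y')$ and the functions $n\Phi-\psi_N(n)\Phi$, together with their infinitesimal versions if $v$ is archimedean.
\item $\Phi\mapsto I_\Phi$ maps $\Sch(Y)$ onto $\Sch(R\bs X,\psi_R)$.
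\item For $\Phi,\Psi\in\Sch(Y')$ we have, with absolute convergence,
\[
\int_N\ip{n\Phi}{\Psi}\psi_N(n)^{-1}\,dn\doteq\int_{R\bs X}I_\Phi\overline{I_\Psi}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (Y2) we may remove the closed set $Y_\psi\setminus Y^\circ$.
This is standard for finite $v$. For archimedean $v$ it follows from \cite[Theorem 2.2.15]{AG}, since the stabilizers are unipotent; cf.~\cite[Lemma 4.10]{LM2}.
The complement is covered by $Y'$ and $Y\setminus Y_\psi$.
On $Y\setminus Y_\psi$ we can divide by $|m-\psi_N|_D|^2$ or, for finite $v$, average over a large compact subgroup of $D$. This gives (1).

Part (2) follows from (1), because $Y^\circ\cong\ker\iota\bs X$ is closed in $Y'$.

In (3), the function $\Phi(n^{-1}y)\overline{\Psi(y)}$ is Schwartz on $N'\times Y'$, and so is its push-forward to $N'\times D^*$. Thus the integrand is Schwartz on $N$.
By Fourier inversion on $D$ the integral is
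\[
\int_{Y^\circ}\int_{N'}\Phi(n^{-1}y)\overline{\Psi(y)}\psi_N(n)^{-1}\,dn\,dy,
\]
where $dy$ comes from an invariant rational form. It remains to integrate $y$ first along the orbits of $N'$.
\end{proof}

Globally, suppose that a theta kernel has the Fourier expansion $\sum_{y\in Y(F)}\Phi(y)$, up to a $D(\A)$-invariant term.
Since the kernel has uniform moderate growth, the sum of the absolute values has moderate growth.
By (Y2) only $Y^\circ(F)$ contributes to the $\psi_N$-th coefficient, which therefore equals $\sum_{R(F)\bs X(F)}I_\Phi(\gamma x)$.
Suppose also that
\begin{itemize}
\item[(Y3)] for $v\notin S$ the function $I_{\Phi_v}$ is supported on $R_vX(\OO_v)$ and $I_{\Phi_v}(e)=1$.
\end{itemize}
Then for rapidly decreasing $f$ on $[X]$ and $I_{\Phi_S}=k^\natural$, unfolding gives
\begin{equation}\label{eq: unfold}
\W(\theta_\Phi(f))=\frac{\Delta_R^S}{\Delta_X^S}\ \overline{\int_{[R]}(kf)(r)\psi_R(r)^{-1}\,dr}.
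\end{equation}

\subsection{A second model}

\begin{lemma}\label{lem: flat}
There are maps $\Phi\mapsto\Phi^\flat$ from $\Theta_v$ to smooth functions on $\Omega'_v$ with the following properties.
\begin{enumerate}
\item $U$ acts on $\Phi^\flat$ by multiplication, while $H$ and the unipotent elements of $L$ act geometrically.
For $v\notin S$ the image of the spherical vector is supported on the integral points and equals $1$ on the primitive ones.
\item $\theta_{\Phi,Z}(e)=\theta_{\Phi,U}(e)+\sum_{w\in\Omega'(F)}\Phi^\flat(w)$.
\item There is a subspace $\Theta_v^\sharp$, stable under $N_G$ and its Lie algebra, which is mapped onto $\Sch(\Omega'_v)$. On it
$\int_Z\ip{z\Phi}{\Psi}\,dz\doteq\int_{\Omega'}\Phi^\flat\overline{\Psi^\flat}$.
\item Every vector can be replaced by one in $\Theta_v^\sharp$ without changing the value of any $(N_G,\psi_G)$-equivariant functional.
\end{enumerate}
\end{lemma}

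\begin{proof}
In this proof we replace $P$ by a rational conjugate which shares a Borel subgroup with $Q$.
Write the points of $J^*$ as $(a,b,c)\in F\oplus\Oct^2\oplus\operatorname{Herm}_2(\Oct)$, where $a$ is the restriction to $Z$ and $(a,b)$ is the restriction to $J\cap U$.
The set $\Omega\cap\{a=0,b\ne0\}$ is a vector bundle over the cone of pure spinors $b$, with five-dimensional fibers $C_b$.
The group $U\cap M$ acts transitively on $C_b$ by translations.

Write a character of $U/Z$ as $(b,\eta)$, where $\eta$ is its restriction to $U\cap M$. Let $b\ne0$.
By ($\Theta$2), the corresponding Fourier coefficient of $\theta_\Phi$ vanishes unless $b$ is pure and $\eta\in C_b^*$, in which case it is
\begin{equation}\label{eq: fiber}
\int_{C_b(\A)}\Phi(0,b,c)\psi(\eta(c))\,dc.
\end{equation}
These pairs form the open subset $b\ne0$ of $\Omega'$. Any non-zero character is $L(F)$-conjugate to one with $b\neq0$.

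Fix a root functional $w_0=(b_0,0)$ and let $\mu_v$ be the local factor of \eqref{eq: fiber} at $w_0$.
The simply connected derived group $L'=\Spin_{12}$ of $L$ is transitive on $\Omega'$ over any field, with stabilizer $\SL_6\ltimes\wedge^2$.
The rational points of the stabilizer fix $\otimes\mu_v$, and they are dense in its $F_v$-points.
Hence the latter group preserves the line $\C\mu_v$ and, being perfect, fixes $\mu_v$.
Put $\Phi^\flat(l^{-1}w_0)=\mu_v(l\Phi)$ for $l\in L'_v$.
The group $L_v$ is generated by $L'_v$ and the stabilizer of $w_0$ in the maximal torus, and this stabilizer multiplies $\mu_v$ by positive scalars.
So $L_v$ acts geometrically up to a positive character, which is trivial on $H_v$. Now (1) and (2) follow from ($\Theta$1) and \eqref{eq: fiber}.

Let $\Omega_*\subset\Omega$ be the set where $(a,b)\ne0$, and put $\Theta_v^\sharp=\sum_{l\in L'_v}l\,\Sch(\Omega_*)$.
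On the set $b\ne0$, the map $\flat$ is restriction to $a=0$ followed by Fourier transform in the fibers, up to a positive normalizing factor.
Thus it maps $\Sch(\Omega_*)$ onto $\Sch(\Omega'\cap\{b\ne0\})$, and $\Theta^\sharp_v$ onto $\Sch(\Omega')$.
The function $a$ is submersive on $\Omega_*$. Hence for $\Psi\in\Sch(\Omega_*)$ and any $\Phi\in\Theta_v$,
\[
\int_Z\ip{z\Phi}{\Psi}\,dz=\int_{a=0}\Phi\overline\Psi.
\]
Apply Plancherel's formula in the fibers. The resulting measure on $\Omega'\cap\{b\neq0\}$ is invariant under the transitive group $L'\cap P$, and at $w_0$ it comes from a rational form. This proves (3).

For (4), smooth $\Phi$ along the root group of $\beta$ by a Schwartz function whose Fourier transform is $1$ at $\psi_G$ and vanishes near $0$.
This root group is $L'$-conjugate into $J\cap U$, so the result lies in $\Theta_v^\sharp$ by ($\Theta$1).
\end{proof}

\subsection{The coefficient along $N_H$}\label{sec: caseA}
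Take $X=G$, $Y=\Omega$, $D=U_H$ and $N'=N_3$.
The map $m$ takes the real part of a Hermitian matrix, and we scale so that $\psi_H|_{U_H}$ is $\diag(0,0,1)$.
Let $x,y,z\in\VV$ be the imaginary parts of the entries $23$, $13$, $12$. Then $N_3$ acts by
\[
(x,y,z)\mapsto(x+ay+cz,\ y+bz,\ z),
\]
and $Y_\psi$ is given by $x^2=y^2=0$, $z=xy=-yx$.
If $z=0$, the simple root group with parameter $b$ fixes the point. This gives (Y2).

If $z\ne0$, then $x,y,z$ is a basis of $\{u\in\VV:uz=0\}$.
The group $G$ is transitive on the non-zero null vectors $z$. The stabilizer of $z$ acts on this three-dimensional space through the full group $\SL_2\ltimes\mathbb G_a^2$ fixing $z$.
So these points form one orbit.
Near them, $m$ is a variable multiple of the Gram matrix of the last column $(y,x,1)$, and hence it is submersive.
For $Y'$ take the set where $m$ is submersive and $x,y,z$ are independent.

Choose a base point with $x\in\VV_1$ and $y\in\VV_2$. Then $R=N_G$, and $\psi_R$ is non-degenerate.
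We write $A_\Phi=I_\Phi$ and $A(\Phi)=A_\Phi(e)$.
To check (Y3), let $t$ lie in the maximal torus of $G$.
Integrality forces $|\alpha(t)|\ge1$ and $|(\alpha+\beta)(t)|\ge1$, whereas a spherical Whittaker function is supported on $|\alpha(t)|,|\beta(t)|\le1$. Hence $t$ is integral.

\subsection{The coefficient along $N_G$}\label{sec: caseB}
Take $X=H$, $Y=\Omega'$ and $N=N_G/Z$. Here $D=(U\cap G)/Z$ and $N'$ is the root group of $\alpha$.
We have $m(a,X,X',d)=(a,\tr X,\tr X',d)$, and we take $\psi_G|_D=(1,0,0,0)$.
An element $s\in N'$ subtracts $s$ times the trace zero part of $X'$ from that of $X$, and fixes the former.

The fiber $Y_\psi$ consists of the $w(X)=(1,X,X^2,0)$ with $X^3=0$, and $N'$ acts on it by $X\mapsto X-sX^2$.
The points with $X^2=0$ are fixed, which gives (Y2).
If $X^2\ne0$, the symplectic space is a free symplectic module of rank two over $F[X]/(X^3)$, so these points form one orbit.
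The map $m$ is submersive there because $1,X,X^2$ are independent.
For $Y'$ take the set where $m$ is submersive and $X'$ is not a scalar.

Let the base point be $w(X_0)$, where
\[
X_0:\quad e_3\mapsto e_2\mapsto e_1\mapsto0,\qquad f_1\mapsto f_2\mapsto f_3\mapsto0.
\]
From now until \S\ref{sec: symplectic}, $R$ denotes the corresponding subgroup. It is the Shalika subgroup $\PGL_2\ltimes U_R$, where $U_R$ is the unipotent radical of the stabilizer of $\langle e_1,f_3\rangle$.
The group $\PGL_2$ has maximal torus $T$. Its unipotent subgroup $N_2$ is embedded diagonally in the root groups of $2\epsilon_2$ and $\epsilon_1+\epsilon_3$.
We write
\[
B_\Phi=I_{\Phi^\flat},\qquad B(\Phi)=B_\Phi(e),\qquad\Per(f)=\int_{[R]}f\psi_R^{-1}.
\]
For $v\notin S$, the function $X\mapsto\Phi_v^\flat(w(X))$ is the characteristic function of $\JJ(\OO_v)$.
If $X$ is integral and $X^2$ is not primitive, then the integral over $s$ is that of a non-trivial character, so it vanishes.
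If $X^2$ is primitive, then $X$ is $H(\OO_v)$-conjugate to $X_0$. This gives (Y3).

\subsection{}
By \eqref{eq: unfold} we have
\begin{align}
\W(\theta_\Phi(\varphi))&=(\Delta_G^S)^{-1}\overline{\W(g\varphi)}&&\text{if }A_{\Phi_S}=g^\natural,\label{eq: globA}\\
\W(\theta_\Phi(f))&=\zeta^S(2)(\Delta_H^S)^{-1}\overline{\Per(kf)}&&\text{if }B_{\Phi_S}=k^\natural.\label{eq: globB}
\end{align}

\begin{proposition}\label{prop: isometry}
At every place, $\Phi\mapsto A_\Phi$ and $\Phi\mapsto B_\Phi$ are continuous surjections from $\Theta_v$ onto $\Sch(N_G\bs G,\psi_G)$ and $\Sch(R\bs H,\psi_R)$. For all $\Phi,\Psi\in\Theta_v$,
\[
\ip{\delta_H\Phi}{\Psi}\doteq\int_{N_G\bs G}A_\Phi\overline{A_\Psi},\qquad\ip{\delta_G\Phi}{\Psi}\doteq\int_{R\bs H}B_\Phi\overline{B_\Psi}.
\]
\end{proposition}

\begin{proof}
Smoothing along the root group of $2\epsilon_3$, as in the proof of Lemma \ref{lem: flat}(4), reduces the statements about $A$ to $\Sch(\Omega)$. They then follow from Lemma \ref{lem: general}.

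For $B$ we first show that $\ip{n\Phi}{\Psi}$ is integrable over $N_G$.
In terms of simple roots, $\varpi_4=(4,6,8,12,9,6,3)$ and $2\rho_E=(34,49,66,96,75,52,27)$. So the spherical function of $\Theta_v$ is in $L^{10}$.
Thus $\Theta_v^{\otimes5}$ is tempered, and the coefficients of $\Theta_v$ are $O(\Xi_E^{1/5})$ \cite{CHH,Su}.
On the positive chamber of $G$, the exponent of $\Xi_E$ is $\rho_G+14(2\alpha+\beta)=33\alpha+17\beta$. This exceeds $5\rho_G=25\alpha+15\beta$.
Hence the coefficients are $O(\Xi_G^{1+\varepsilon})$ on $G$ for some $\varepsilon>0$, which gives integrability.

By Lemma \ref{lem: flat}(3),(4) and Lemma \ref{lem: general}(1), we may assume that $\Phi,\Psi\in\Theta_v^\sharp$ and $\Phi^\flat,\Psi^\flat\in\Sch(Y')$.
Integrate first over $Z$ and apply Lemma \ref{lem: general}(2),(3).
In both cases continuity follows from the closed graph theorem.
\end{proof}

\section{The Shalika period}\label{sec: shalika}

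Let $x_1,x_2,x_3$ be the root subgroups of $\epsilon_1+\epsilon_3$, $\epsilon_2+\epsilon_3$, $2\epsilon_3$, and let $y_1,y_2\subset U_R$ be those of $-\epsilon_2-\epsilon_3$, $-2\epsilon_3$.

\subsection{A common Fourier coefficient}\label{sec: common}

\begin{proposition}\label{prop: common}
The characters $\psi_G$, $\psi_H$ and the base point of \S\ref{sec: caseA} can be chosen so that the character of $N_G$ obtained there is $\psi_G$, so that $\psi_R=\psi_H$ on $R\cap N_H$, and so that
\begin{equation}\label{eq: common}
A(\Phi)=\int_{F_S^3}B\big(x_1(a_1)x_2(a_2)x_3(a_3)\Phi\big)\psi(-a_3)\,da,\qquad\Phi\in\Theta_S.
\end{equation}
\end{proposition}

\begin{proof}
Let $V$ be the intersection of $P$, $Q$ and the unipotent group with Lie algebra $\mathfrak e_{\ge1}$. It contains $N_G\times N_H$, and
\[
V=(V\cap U)\rtimes(V\cap L)=(V\cap J)\rtimes(V\cap M).
\]
We compute one Fourier coefficient of $\theta_\Phi$ along $V$ by means of each decomposition.

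The functional $w(X_0)$ vanishes outside degree one. So its restriction to $V\cap U$ is fixed by $V\cap L$.
The group $V\cap U$ contains the root group of $\beta$ and the part $\JJ_{\ge-1}$ of the weight space of $\alpha+\beta$.
Therefore the points of $\Omega'$ with the same restriction are exactly the $w(X)$ with $X\in\mathcal X=X_0+\JJ_{\ge2}$.
Thus $V\cap L$ acts on $\mathcal X$.
For reasons of degree, it translates the component in $\JJ_2$ by a homomorphism $j:V\cap L\to\JJ_2$ which is trivial in degrees $\ge2$.

The space $\JJ_2$ is the sum of two lines, of weights $\epsilon_1-\epsilon_3$ and $\epsilon_2+\epsilon_3$.
The map $j$ sends the root groups of $\alpha$, $\epsilon_1-\epsilon_2$ and $\epsilon_2-\epsilon_3$ onto the first line, and that of $2\epsilon_3$ onto the second.
Choose a linear form $\ell$ which is non-zero on both lines. Let $\chi$ be the character of $[V]$ given by $w(X_0)$ on $V\cap U$ and by $\ell\circ j$ on $V\cap L$.
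Let $\psi_G$ and $\psi_H$ be its restrictions. They are non-degenerate, and we parametrize $x_3$ so that $\psi_H(x_3(a))=\psi(a)$.
Since $\chi$ is trivial on the stabilizer of $X_0$ in $V\cap L$, we have $\psi_R=\psi_H$ on $R\cap N_H$.

The orbit map identifies the product of $x_1,x_2,x_3$ and the root group of $\alpha$ with $\mathcal X$.
By Lemma \ref{lem: flat}(2), the $\chi$-th coefficient of $\theta_\Phi$ unfolds to $\int_{\mathcal X(\A)}\Phi^\flat(w(X))\psi(\ell(X))\,dX$.
The factors outside $S$ are $1$, so this is the right-hand side of \eqref{eq: common}. It is not identically zero.

Now use ($\Theta$2). A point of $\Omega(F)$ which agrees with $\chi$ on $V\cap J$ lies in the fiber $Y_\psi$ of \S\ref{sec: caseA}.
The group $V\cap J$ contains $\VV_{\ge0}$ in weight $\epsilon_2+\epsilon_3$ and $\VV_{\ge-1}$ in weight $\epsilon_1+\epsilon_3$. These have degree $\ge2$, so $\chi$ is trivial on them.
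It follows that $x\in\VV_{\ge1}$ and $y\in\VV_{\ge2}$.
The points with $z=0$ contribute nothing, by (Y2).
The others fall into $N_3$-orbits according to the components of $x$ in $\VV_1$ and of $y$ in $\VV_2$. These components are fixed by $V\cap M$, so the orbits are also $V\cap M$-orbits.

An orbit contributes only if $\chi$ is trivial on its stabilizer. In particular, the character of $N_G$ attached to it must be $\psi_G$.
Distinct orbits are conjugate under the torus of $G$, which acts freely on non-degenerate characters. Hence at most one orbit contributes.
Since the coefficient is non-zero, exactly one does. If we take the base point in that orbit, its contribution is $A(\Phi)$.
\end{proof}

\subsection{Test functions}
Let $h_0\in C_c^\infty(H_S)$ and $\phi\in\Sch(F_S)$ be factorizable. Assume that $\hat\phi(t)=\int\phi(a)\psi(at)\,da$ lies in $C_c^\infty(F_S^\times)$. Define
\[
h_s=\big(\hat\phi(t)|t|^{s-3}d^\times t\big)*h_0,\qquad h=h_1,
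\]
where $t\in T_S$. The following is a form of the unfolding of Bump--Ginzburg \cite{BG}.

\begin{proposition}\label{prop: BG}
There is a factorizable $k\in\Sch(H_S)$ such that
\begin{equation}\label{eq: hk}
B(k\Phi)=A(h\Phi),\qquad\Phi\in\Theta_S,
\end{equation}
and such that for every Schwartz function $f$ on $[H]$,
\begin{equation}\label{eq: residue}
\Per(kf)=2\lim_{s\to1^+}\zeta^S(s)^{-1}\int_{T(\A^S)}\W(t\,h_sf)|t|^{s-3}\,d^\times t.
\end{equation}
The integral converges for large $\Re s$ and extends holomorphically to $\Re s>1$.
\end{proposition}

\begin{proof}
Let $V_0=N_2U_R$. Obtain $V_1$ from $V_0$ by replacing $y_1$ with $x_1$, and $V_2$ from $V_1$ by replacing $y_2$ with $x_2$.
Then $V_2$ is the product of all the positive root groups except $x_3$.
Each $V_i$ carries the character which agrees with $\psi_H$ on the roots $\epsilon_1-\epsilon_2$, $\epsilon_2-\epsilon_3$ and is trivial on the other factors. Write $f^{V_i}$ for the Fourier coefficient.

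The groups $x_i$ and $y_i$ normalize $V_{i-1}\cap V_i$ together with its character, and the commutator puts them in duality.
Root exchange \cite[\S7.1]{GRS4} gives
\[
(\phi'(x_i)f)^{V_{i-1}}(t)=|t|^{-1}(\hat\phi'(y_i)f)^{V_i}(t),\qquad t\in T(\A),\ \phi'\in\Sch(\A).
\]
Here $\phi'(x_i)$ means smoothing along $x_i$, and $\hat\phi'$ is the Fourier transform for this duality. The factor $|t|^{-1}$ appears because $t$ scales $x_i$ by $t$ and $y_i$ by $t^{-1}$.
Outside $S$ we take $\phi'$ to be the characteristic function of $\OO_v$.

Put $h'=\phi(x_3)*h_0$. By the Dixmier--Malliavin theorem, applied at each place, we can write $h'=\sum\hat\phi'_j(y_2)*h'_j$. Let $h''=\sum\phi'_j(x_2)*h'_j$.
Obtain $k$ from $h''$ in the same way, using $y_1$ and $x_1$. Then
\[
(kf)^{V_0}(t)=|t|^{-2}(h'f)^{V_2}(t)=|t|^{-2}\sum_{a\in F^\times}\hat\phi(at_S)\,\W(at\,h_0f).
\]
The last step is the Fourier expansion along $x_3$, which has no constant term because $\hat\phi(0)=0$.
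Thus the integral in \eqref{eq: residue} equals $\int_{[T]}(kf)^{V_0}(t)|t|^{s-1}d^\times t$.

Now $(kf)^{V_0}$ is the constant term of a smooth rapidly decreasing function on $[\PGL_2]$, whose mean value is $\frac12\Per(kf)$.
By the equidistribution of long horocycles, its average over the ideles of norm $\varepsilon$ tends to this mean value as $\varepsilon\to0$.
The idele classes of norm one have volume $\zeta_*^S$, and \eqref{eq: residue} follows.

Locally, suppose that $\mu$ is a $V_{i-1}$-equivariant functional. Then $a\mapsto\mu(x_i(a)\xi)$ is a Schwartz function, since $y_i$ acts on it by modulation.
Its integral $\mu'(\xi)$ is $V_i$-equivariant, and $\mu(\phi'(x_i)\xi)=\mu'(\hat\phi'(y_i)\xi)$.
Applying this twice to $B$ we get $B(k\Phi)=B''(h'\Phi)$. Moreover, $B''(t\Phi)=|t|^2B''(\Phi)$.
By \eqref{eq: common},
\[
\int B''(x_3(a)h_0\Phi)\psi(-ta)\,da=|t|^{-3}A(t\,h_0\Phi).
\]
Parseval's formula now gives \eqref{eq: hk}.
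\end{proof}

We will evaluate \eqref{eq: residue} by the Casselman--Shalika formula.
If $\W^\circ$ is the normalized spherical Whittaker function of a representation $\Sigma_v$, then
\begin{equation}\label{eq: CS}
\int_{T_v}\W^\circ(t)|t|^{s-3}\,d^\times t=L(s,\Sigma_v,\Spin)/\zeta_v(2s).
\end{equation}

\section{A uniqueness property}\label{sec: technical}

Fix a place $v$. We call a unitary representation $\Sigma$ of $H_v$ of finite length \emph{good} if it satisfies two conditions.
Its space of Whittaker functionals is one-dimensional, and every exponent of $T$ in its unnormalized Jacquet module along $U_H$ has absolute value $|t|^a$ with $a>2$.

If the Langlands exponents are $\nu_1,\nu_2,\nu_3$, then $a\ge3-\frac12\sum|\nu_i|$. So the second condition holds when all $|\nu_i|<\frac12$.
Hence the local components of generic cusp forms on $H$ are good. So are the representations induced from local components of cusp forms on $\PGL_3$.

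\begin{lemma}\label{lem: shalika}
A good representation has at most one $(R,\psi_R)$-equivariant functional, up to a scalar.
\end{lemma}

\begin{proof}
Given such a functional $\mu$, form $\mu''$ as in the previous proof. By Fourier inversion, $\mu''$ determines $\mu$.
Consider the Fourier transform of $a\mapsto\mu''(x_3(a)\xi)$.
By $T$-equivariance it is smooth on $F_v^\times$, where it equals $|t|^{-3}\lambda(t\xi)$ for some Whittaker functional $\lambda$.
It suffices to show that $\lambda=0$ implies $\mu=0$.

If $\lambda=0$, then $\mu''(x_3(a)\xi)$ is a polynomial in $a$ and $\bar a$ of bounded degree. (It is constant if $v$ is finite.)
If $\mu''\neq0$, a coefficient of top degree is a non-zero $U_H$-invariant functional. It transforms under $T$ by a character of absolute value $|t|^{a'}$ with $a'\le2$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem: unique}
\begin{enumerate}
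\item Let $\pi$ be an irreducible unitary representation of $G_v$. At most one irreducible generic unitary representation of $H_v$ receives a non-zero $G_v$-invariant intertwining map from $\Theta_v\otimes\bar\pi$.
\item Let $\Sigma$ be good. At most one irreducible generic unitary representation of $G_v$ receives a non-zero $H_v$-invariant intertwining map from $\Theta_v\otimes\bar\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p:\Theta_v\otimes\bar\Sigma\to\pi$ be as in (2), and let $\lambda$ be the Whittaker functional of $\pi$.
If $B_\Phi=0$, then $g\delta_G\Phi=0$ for all $g$, by Proposition \ref{prop: isometry}. Hence $g\delta_Gp(\Phi\otimes\xi)=0$.
Since the stable integral is non-zero on $\pi$, we get $\lambda(p(\Phi\otimes\xi))=0$.

Thus $\lambda\circ p$ descends to an invariant pairing of $\Sch(R\bs H,\psi_R)$ with $\bar\Sigma$.
By Frobenius reciprocity and Lemma \ref{lem: shalika}, this pairing is unique up to a scalar.
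So the functions $x\mapsto\lambda(p(x\Phi\otimes\xi))$, which lie in the Whittaker model of $\pi$, do not depend on $\pi$ up to a scalar. This proves (2).
Part (1) is proved in the same way, using $A$ and the uniqueness of Whittaker functionals.
\end{proof}

\section{Reduction to $\PGSp_6$}\label{sec: reduction}

\subsection{The main identity}
Let $g\in C_c^\infty(G_S)$ be factorizable, and let $h,k$ be as in Proposition \ref{prop: BG}.
Choose $\Phi_1,\Phi_2\in\Theta_S$ with $A_{\Phi_1}=g^\natural$ and $B_{\Phi_2}=k^\natural$.

\begin{proposition}\label{prop: vector}
We have $h^*\delta_H\Phi_1=g^*\delta_G\Phi_2$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop: isometry}, the inner products of the two vectors with any $\Psi$ are $\overline{A(gh\Psi)}$ and $\overline{B(kg\Psi)}$. These are equal by \eqref{eq: hk}.
\end{proof}

Let $\pi$ be in the generic spectrum of $G$. Choose $\varphi\in\pi$ and $g$ with $\W(g\varphi)\ne0$, and put $\mathcal F=\theta_{\Phi_1}(\varphi)$. By \eqref{eq: globA}, $\W(\mathcal F)\ne0$.
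Let $f$ be a Schwartz function on $[H]$ with the following property.
\begin{equation}\label{eq: cond}
\text{All $\theta_\Phi(f)$ are cusp forms whose projection to the generic spectrum lies in $\pi$.}
\end{equation}
Apply the functional $\Phi\mapsto\ip{\theta_\Phi(\varphi)}{f}=\ip{\theta_\Phi(f)}{\varphi}$ to Proposition \ref{prop: vector}. We get
\[
\ip{h^*\delta_H\mathcal F}{f}=\ip{\delta_G\theta_{\Phi_2}(f)}{g\varphi}=\kappa_\pi^{-1}\W(\theta_{\Phi_2}(f))\overline{\W(g\varphi)}.
\]
By \eqref{eq: globA} and \eqref{eq: globB} this becomes
\begin{equation}\label{eq: star}
\frac{\kappa_\pi}{\Delta_G^S}\,\ip{h^*\delta_H\mathcal F}{f}=\frac{\zeta^S(2)}{\Delta_H^S}\,\W(\mathcal F)\,\overline{\Per(kf)}.
\end{equation}

We also need a consequence of the Jacquet--Shalika classification of isobaric sums.
In neither type does $\Pi$ contain a sum $\rho\boxplus\rho^\vee$ with $\rho$ cuspidal on $\GL_1$ or $\GL_2$.
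Hence any automorphic form on $G$ with the Satake parameters of $\pi$ is cuspidal.
Likewise, by ($\Theta$3), the constant terms of $\theta(\pi)$ along the two non-Siegel maximal parabolic subgroups vanish. (Here we use the transfer \cite{CFK} for the symplectic factor of a Levi subgroup.)

\subsection{Type (II)}\label{sec: typeII}
Here $\theta(\pi)$ is cuspidal. By Lemma \ref{lem: unique}(1), its projection to the generic spectrum lies in a single representation $\Sigma$.
Let $f\in\Sigma$. Then \eqref{eq: cond} holds, by ($\Theta$3), the remark above and Lemma \ref{lem: unique}(2). Moreover,
\[
\ip{h^*\delta_H\mathcal F}{f}=\kappa_\Sigma^{-1}\W(\mathcal F)\overline{\W(hf)}.
\]
Choose the data so that $\W(hf)\neq0$. We have $L^S(s,\Sigma,\Spin)=\zeta^S(s)L^S(s,\Pi)$.
The limit in \eqref{eq: residue} is finite, so by \eqref{eq: CS} no $\Pi_i$ is the trivial character, and
\[
\Per(kf)=2L^S(1,\Pi)\W(hf)/\zeta^S(2).
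\]
Thus \eqref{eq: star} reads $\kappa_\pi/\Delta_G^S=2L^S(1,\Pi)\,\kappa_\Sigma/\Delta_H^S$.
Since $L^S(s,\Sigma,\Ad)=L^S(s,\pi,\Ad)L^S(s,\Pi)$ and $\vol([H])=2$, we obtain
\begin{equation}\label{eq: cpicsigma}
c_\pi=c_\Sigma.
\end{equation}

\subsection{Type (I)}
Let $I(\tau)$ be the automorphic representation of $H(\A)$ induced from $\tau$, and let $\nu$ be the usual extension of $|\det|$ from $M_H$ to $H(\A)$.
Write $\mathcal E(\xi,z)$ for the Eisenstein series of $\xi\nu^z$, and $M(z)$ for the intertwining operator. Both are holomorphic at $z=0$.
Put $\Lambda=|L^S(1,\tau)|^2\ne0$. Let $d=2$ if $\tau\cong\tau^\vee$, and $d=1$ otherwise.

Consider the constant term of $\theta_\Phi$ along $U_H$. By ($\Theta$2) it is $\theta_{\Phi,J}$ plus a sum over the points of $\Omega(F)$ with zero real part.
For such a point, $x,y,z$ span a subspace of dimension $1$ or $2$ with zero multiplication.
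Its stabilizers in $G$ and in $M_H$ therefore contain, as a normal subgroup, the unipotent radical of a proper parabolic subgroup.
Hence only the part of $\theta_{\Phi,J}$ with character $|t|^3$ pairs non-trivially with cusp forms, whether on $G$ or on $M_H$.

It follows that the constant term $\mathcal F_{P_H}$ lies in $I(\tau)+I(\tau^\vee)$. Let $\mathcal F_\tau$ be its component in $I(\tau)$.

\begin{lemma}\label{lem: eis}
$\W(\mathcal E(\mathcal F_\tau,0))=d\,\W(\mathcal F)$.
\end{lemma}

\begin{proof}
By continuity it suffices to prove this for the $K$-finite elements $\mathcal F$ of $\theta(\pi)$.
By Franke's theorem \cite{Fr}, $\mathcal F$ is the sum of a cusp form and $\Res_{z=0}\mathcal E(\xi_z,z)$, where $\xi_z$ is a meromorphic germ with values in $I(\tau)+I(\tau^\vee)$.
The cusp form is not generic, because of the shape of $\Pi$.

By the functional equation we may replace $\xi_z$ by $\frac12(\xi_z-M(-z)\xi_{-z})$. Then $\mathcal F_{P_H}=2\Res_{z=0}\xi_z\nu^z$.
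This contains no power of $\log\nu$, so the pole of $\xi_z$ is at most simple. Thus the Eisenstein part of $\mathcal F$ is $\frac12\mathcal E(\mathcal F_{P_H},0)$.
This is the assertion if $\tau\cong\tau^\vee$.
Otherwise, taking constant terms gives $\mathcal F_{P_H}=\mathcal F_\tau+M(0)\mathcal F_\tau$, so that $\mathcal E(\mathcal F_{P_H},0)=2\mathcal E(\mathcal F_\tau,0)$.
\end{proof}

Let $\Jac$ be the Jacquet integral over $F_S$, formed with the global Whittaker functional of $\tau$. By Shahidi's formula,
\[
\W(\mathcal E(\xi,z))=\Jac(\xi\nu^z)/\Lambda(z),\qquad\Lambda(z)=L^S(1+2z,\tau^\vee)L^S(1+4z,\tau).
\]
The functions $\Lambda(z)$ and $\Jac(\xi\nu^z)$ are entire and of polynomial growth in vertical strips. Fix $\xi\in I(\tau)$ and put
\[
f=\frac1{2\pi i}\int_{\Re z\gg0}e^{z^2}\Lambda(z)\,\mathcal E(\xi,z)\,dz.
\]
This is a pseudo-Eisenstein series and a Schwartz function on $[H]$.
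Unfold it against $\theta_\Phi$. By the description of the constant term above, $\theta_\Phi(f)$ depends only on the value of the integrand at $z=0$.
It is thus given by an $H(\A)$-invariant map on $\Theta\otimes\overline{I(\tau)}$.
The projection of this map to $\pi$ is non-zero, since $\mathcal F_\tau\ne0$. So \eqref{eq: cond} holds, as in \S\ref{sec: typeII}.

We now compute both sides of \eqref{eq: star}.
For the Tamagawa measure on $\GL_3(\A)$, the integral points outside $S$ have volume $(\zeta_*^S\zeta^S(2)\zeta^S(3))^{-1}$. Hence for any $\mathcal F'\in\theta(\pi)$,
\[
\ip{\mathcal F'}{f}=\Lambda\,\frac{\zeta_*^S\zeta^S(2)\zeta^S(3)}{\Delta_H^S}\int_{\bar U_H(F_S)}(\mathcal F'_\tau(u),\xi(u))\,du,
\]
where $(\cdot,\cdot)$ is the Petersson product for the probability measure on $[\PGL_3]$.
Use \eqref{eq: jacquet} and the formula $c_\tau=1$ for the general linear group \cite[\S4]{LM1}. Together with Lemma \ref{lem: eis}, they give
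\begin{align*}
\ip{h^*\delta_H\mathcal F}{f}&=\Lambda\,\frac{\zeta_*^SL^S(1,\tau,\Ad)}{\Delta_H^S}\,\Jac(\mathcal F_\tau)\overline{\Jac(h\xi)}\\
&=d\Lambda^2\,\frac{\zeta_*^SL^S(1,\tau,\Ad)}{\Delta_H^S}\,\W(\mathcal F)\overline{\Jac(h\xi)}.
\end{align*}
Here $\Ad$ is eight-dimensional.

In the Whittaker function of $f$ the factor $\Lambda(z)$ cancels, and we may move the contour to $\Re z=0$. By \eqref{eq: CS}, the integral in \eqref{eq: residue} equals, for $s>1$,
\[
\frac1{2\pi i}\int_{\Re z=0}e^{z^2}\Jac\big(h_s(\xi\nu^z)\big)\frac{\zeta^S(s+3z)\zeta^S(s-3z)L^S(s+z,\tau)L^S(s-z,\tau^\vee)}{\zeta^S(2s)}\,dz.
\]
As $s=1+\varepsilon\to1$, only a neighborhood of $z=0$ survives the division by $\zeta^S(s)$. Since
\[
\frac1{2\pi}\int_{\mathbb R}\frac{\varepsilon\,dy}{\varepsilon^2+9y^2}=\frac16,
\]
we get $\Per(kf)=\frac13\zeta_*^S\Lambda\,\Jac(h\xi)/\zeta^S(2)$.
Choose the data so that $\Jac(h\xi)\ne0$. Then \eqref{eq: star} becomes
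\[
\kappa_\pi=\frac{\Delta_G^S}{3d\,\Lambda\,L^S(1,\tau,\Ad)}=\frac{\Delta_G^S}{3d\,L^S(1,\pi,\Ad)}.
\]
This proves Theorem \ref{thm: main} in type (I).

\section{The symplectic group}\label{sec: symplectic}

By \eqref{eq: cpicsigma} it remains to compute $c_\Sigma$. Recall that $\Pi$ does not contain the trivial character.

\subsection{Restriction to $\Sp_6$}
Let $\sigma$ be the $\psi_H$-generic constituent of the restriction of $\Sigma$ to $\Sp_6(\A)$.
Let $X(\Sigma)$ be the group of quadratic Hecke characters $\omega$ with $\Sigma\otimes\omega=\Sigma$.
By \cite[\S3]{LM1}, $\sigma$ lies in the generic spectrum and $c_\sigma=|X(\Sigma)|\,c_\Sigma$.

\begin{lemma}\label{lem: twists}
$|X(\Sigma)|=1+r$.
\end{lemma}

\begin{proof}
If $\omega\in X(\Sigma)$, then $L^S(s,\omega)L^S(s,\Pi\otimes\omega)=L^S(s,\Sigma,\Spin)$ has a pole at $s=1$. So $\omega$ is trivial or is one of the $\Pi_i$.

Conversely, suppose that $\omega$ is one of the $\Pi_i$. Then $\sigma$ has a non-zero theta lift to the orthogonal group of some six-dimensional space $q$ with discriminant character $\omega$ \cite{Ya}.
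Let $x$ be a similitude over $F_v$ whose factor $a$ satisfies $\omega_v(a)=-1$.
Then $\sigma_v^x$ lifts to the space $aq_v$, which lies in a different Witt tower.
By the conservation relation \cite{SZ}, the first occurrences of a single representation in these two towers have dimensions adding up to at least $16$. Hence $\sigma_v^x\not\cong\sigma_v$.
Thus $\Sigma_v$ is induced from the kernel of $\omega_v$ whenever $\omega_v\ne1$, and $\Sigma\otimes\omega\cong\Sigma$.
The two spaces are equal because the generic spectrum is multiplicity free.
\end{proof}

It is therefore enough to show that $c_\sigma=2^{k-1}$.
For $\Sp_{2n}$ this is \cite[Theorem 1.1]{LMM} when the archimedean components are tempered.
We follow the route $\Sp_6\to\Or_8\to\Sp_8$ of \cite{LMM} and use \S\ref{sec: stable} to dispense with the hypothesis.

\subsection{Two theta lifts}
Choose a quadratic character $\chi$ which does not occur in $\Pi\boxplus1$, and put $\tau=(\Pi\boxplus1)\otimes\chi$.
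Let $\mu_2\subset\Or_8$ be generated by the reflection which preserves the Whittaker datum. For $\Or_8$ we include the average over $\mu_2$ in both $\W$ and $\delta$.

Let $\sigma_1$ be the theta lift of $\sigma$ to $\Or_8$.
Twist it by $\chi$ composed with the spinor norm, normalized to be trivial on $\mu_2$. Let $\sigma_2$ be the theta lift of this twist to $\Sp_8$.
Neither $\Pi$ nor $\tau$ contains the trivial character. So by \cite{GRS3}, both lifts are cuspidal and generic, and the earlier lifts in the towers vanish. The transfer of $\sigma_2$ is $\tau\boxplus1$.

The lifts lie in the generic spectrum (cf.~\cite[\S11]{LMM}).
Indeed, the Whittaker coefficient of a lift in the opposite direction is the residue of a Rankin--Selberg integral \cite{GRS3}. It therefore vanishes on non-generic forms, and the claim follows by adjunction.

\begin{lemma}\label{lem: theta}
$c_{\sigma_2}=4c_\sigma$.
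\end{lemma}

\begin{proof}
The Schr\"odinger models of both Weil representations fit into \S\ref{sec: general}.
Here $Y$ is the space of quadruples of vectors in the standard representation of the source group $X$, and $m$ is the Gram matrix. The group $N'$ is the unitriangular subgroup of $\GL_4$, and $Y'$ is the set of independent quadruples.
Condition (Y1) follows from Witt's theorem.
A dependent quadruple in $Y_\psi$ is $N'$-conjugate to one in which one of the first three vectors is zero, which gives (Y2).
Condition (Y3) is checked as in \S\ref{sec: caseA}.
The group $R$ is the maximal unipotent subgroup of $X$, multiplied by $\mu_2$ if $X=\Or_8$.
When $\Or_8$ is the target, $\mu_2$ acts by Fourier transform in the last vector, and it fixes $I_\Phi$ by Fourier inversion.

Let $\Pi'$ be $\Pi$ for the first lift and $\tau$ for the second. The Rallis inner product formula \cite{GQT} states that
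\[
\ip{\theta_\Phi(\varphi)}{\theta_\Psi(\varphi')}=C\,L^S(1,\Pi')\int_{X_S}\ip{x\Phi}{\Psi}\overline{\ip{x\varphi}{\varphi'}}\,dx.
\]
Here and below $C$ denotes non-zero constants which depend only on $F$, $\psi$ and $S$.
The integral converges absolutely when the exponents are smaller than $1$, as they are here, and it is bounded by fixed seminorms of $\Phi$ and $\Psi$.
So by Lemma \ref{lem: stable} we may apply the stable integral of the target group under the integral sign.
Write $I_\Phi=g^\natural$ and $I_\Psi=g'^\natural$. By Lemma \ref{lem: general},
\[
\ip{\delta\theta_\Phi(\varphi)}{\theta_\Psi(\varphi')}=C\,L^S(1,\Pi')\int_{X_S}\int_{R_S}\phi_u(x)\psi_R(u)^{-1}\,du\ \overline{\ip{x\varphi}{\varphi'}}\,dx,
\]
where $\phi_u(x)=\int\overline{g(uyx)}g'(y)\,dy$.
The map $u\mapsto\phi_u$ is a moderate function on $X_S$ with values in $\Sch(X_S)$.
A second application of Lemma \ref{lem: stable} shows that the double integral is $\overline{\ip{\delta g\varphi}{g'\varphi'}}$.
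By \eqref{eq: unfold}, each lift therefore multiplies the constant in \eqref{eq: kappa} by $C/L^S(1,\Pi')$.

We have $L^S(s,\sigma_2,\Ad)=L^S(s,\sigma,\Ad)L^S(s,\Pi)L^S(s,\tau)$. So the ratio $c_{\sigma_2}/c_\sigma$ is independent of $\sigma$ and $\chi$.
To evaluate it, let $\sigma$ be the descent of a sum of seven distinct non-trivial quadratic characters with trivial product.
Then $\sigma$ and $\sigma_2$ are tempered at the archimedean places, and \cite[Theorem 1.1]{LMM} gives $2^8/2^6=4$.
\end{proof}

\subsection{The descent}
The representation $\sigma_2$ is what \cite{LMM} calls the regular descent of $\tau$. We recall the results proved there about such descents.

Let $W$ be a section of the representation of the metaplectic cover of $\Sp_{16}(F_v)$ induced from the Whittaker model of $\tau_v$, and let $\phi\in\Sch(F_v^4)$.
Let $\mathcal A(W,\phi,x,s)$ be the Fourier--Jacobi transform. This is the Whittaker function of $x\in\Sp_8(F_v)$ defined as in \cite[(4.3)]{LM2}.
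For $W'$ in the Whittaker model of $\sigma_{2,v}^\vee$ put
\[
\mathcal Z(W',W,\phi)=\int_{N\bs\Sp_8}W'(x)\mathcal A(W,\phi,x,\tfrac12)\,dx.
\]
As in \cite[(5.2)]{LM2}, a local constant $c_v$ is defined by
\begin{equation}\label{eq: local}
\stint_N\mathcal Z(nW',W,\phi)\psi_N(n)\,dn=c_v\,W'(e)\,\mathcal A(M(\tfrac12)W,\phi,e,-\tfrac12).
\end{equation}
With the normalizations of \cite{LMM}, the following hold.
\begin{itemize}
\item The conjectured value $c_{\sigma_2}=2^{k+1}$ is equivalent to $\prod_vc_v=1$ \cite[Theorem 9.5]{LMM}.
\item If $v$ is finite, or if the local data are tempered, then $c_v$ is the value of the central character of the local descent at $-1$ \cite[Theorem 10.4]{LMM}.
(The other factors in that theorem are trivial here, because the rank is $4$ and $\tau$ has trivial central character.)
\end{itemize}

\begin{lemma}\label{lem: continuation}
The second assertion also holds at the archimedean places where $\tau_v$ is not tempered.
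\end{lemma}

\begin{proof}
A generic representation is its own standard module. So $\tau_v$ and $\sigma_{2,v}$ are members of the families
\begin{align*}
\tau(\lambda)&=\rho_1|\cdot|^{\lambda_1}\times\dots\times\rho_l|\cdot|^{\lambda_l}\times\tau_0\times\rho_l^\vee|\cdot|^{-\lambda_l}\times\dots\times\rho_1^\vee|\cdot|^{-\lambda_1},\\
\sigma(\lambda)&=\rho_1|\cdot|^{\lambda_1}\times\dots\times\rho_l|\cdot|^{\lambda_l}\rtimes\sigma_0.
\end{align*}
Here the $\rho_i$ are square-integrable, $\tau_0$ and $\sigma_0$ are tempered, and $e(\lambda)=\max|\Re\lambda_i|<\frac12$.
The central character of $\sigma(\lambda)$ is independent of $\lambda$.
For imaginary $\lambda$ in general position, $\sigma(\lambda)$ is the tempered generic representation with transfer $\tau(\lambda)\boxplus1$. There \eqref{eq: local} holds with the asserted constant.

Let $W$ and $W'$ be the Jacquet integrals of flat sections. We require the support of $W$ modulo the Siegel parabolic to be a compact subset of the open orbit of the Jacobi group.
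These functions are holomorphic in $\lambda$, and they satisfy the usual majorizations with exponent $e(\lambda)+\varepsilon$, locally uniformly \cite[\S2]{BP}.
By the support condition, the integral defining $\mathcal A(W,\phi,\cdot,\frac12)$ runs over a fixed compact set.
As in \cite[Lemmas 4.6 and 4.11]{LM2}, the integrand of $\mathcal Z$ in Iwasawa coordinates, including the modulus character, is then bounded by
\[
|\det t|^{1-2e(\lambda)-2\varepsilon}\prod_{i=1}^4(1+|t_i/t_{i+1}|)^{-m}\qquad(t_5=1)
\]
for any $m$. So $\mathcal Z$ converges locally uniformly in $\lambda$.
Since $\mathcal Z$ is invariant under $\Sp_8$, the function $x\mapsto\mathcal Z(xW',W,\phi)$ is moderate, again locally uniformly. By Lemma \ref{lem: stable}, the left-hand side of \eqref{eq: local} is holomorphic in $\lambda$.

The integral defining $M(\frac12)$ converges when $e(\lambda)<\frac12$, and the one defining $\mathcal A$ always converges \cite[Lemma 4.9]{LM2}.
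So the factor multiplying $c_v$ on the right is holomorphic as well.
Thus \eqref{eq: local} holds for our data, with the asserted constant, on the whole connected region $e(\lambda)<\frac12$.

Finally, at the given $\lambda$ these data suffice to determine $c_v$.
The functionals $\mathcal Z(\cdot,W,\phi)$ obtained from them are not all zero, because the Kirillov model of $\tau_v$ contains all compactly supported functions.
They span an invariant, hence dense, subspace of $\sigma_{2,v}$. So the left-hand side of \eqref{eq: local} does not vanish identically on them.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}
The central character of $\sigma_2$ is automorphic. Hence $\prod_vc_v=1$ by Lemma \ref{lem: continuation}, and $c_{\sigma_2}=2^{k+1}$.
By Lemma \ref{lem: theta}, $c_\sigma=2^{k-1}$. By Lemma \ref{lem: twists} and \eqref{eq: cpicsigma},
\[
c_\pi=c_\Sigma=2^{k-1}/(1+r).
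\]
This is the theorem in type (II). Type (I) was proved in \S\ref{sec: reduction}.\qed

\end{document}
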